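\documentclass[12pt]{article}
\usepackage[margin=24mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\vol}{\operatorname{vol}}

\title{List-decoding and list-recovery of Reed--Solomon codes\\ up to capacity in characteristic $n^{\Omega(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Reed--Solomon (RS) codes over prime fields were recently shown to be list-decodable up to capacity with polynomial list size, for any evaluation points. Over fields of fixed characteristic the same statement is false. We study the range in between, where the characteristic grows but is much smaller than the dimension of the code. We prove that \emph{every} RS code of length $n$ over a field of characteristic $n^{\Omega(1)}$ is list-decodable and list-recoverable up to capacity with polynomial list size, and has mutual correlated agreement up to capacity. In particular, this holds for all RS codes over $\F_{p^s}$ for any fixed $s$. For list-recovery the condition is sharp: a family of full-length RS codes has polynomial lists up to capacity if and only if the degrees of its fields over their prime fields are bounded. The proof carries out hidden-derivative interpolation on an algebraic variety, one power of $p$ at a time, and uses the Brunn--Minkowski inequality to compare the Hilbert function of that variety at different scales.
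\end{abstract}

\section{Introduction}

Let $\F_q$ be a finite field of characteristic $p$, and let $\alpha_1,\ldots,\alpha_n\in\F_q$ be distinct. The $[n,k]$ Reed--Solomon (RS) code with these evaluation points is
$$\{(f(\alpha_1),\ldots,f(\alpha_n)): f\in\F_q[X],\ \deg f<k\}.$$
Its \emph{rate} is $R=k/n$, and it is \emph{full-length} if $n=q$. The rate determines the minimum distance of the code. The number of codewords in a larger Hamming ball is more delicate, and turns out to depend on the field. This paper is about that dependence.

\paragraph{List-decoding of RS codes.}
A code is $(\gamma,L)$ \emph{list-decodable} if every Hamming ball of radius $\gamma n$ contains at most $L$ codewords. Every RS code has polynomial list size up to the Johnson radius $1-\sqrt R$ \cite{GS99}, and no code has it beyond the \emph{capacity} $1-R$.

The first results beyond the Johnson radius used random evaluation points \cite{RW14,FKS22}. Goldberg, Shangguan and Tamo \cite{GST} passed this radius at every rate, reaching $1-\frac{2R}{R+1}$ over fields of polynomial size. Random RS codes are now known to attain capacity, even over fields of linear size \cite{BGM23,GZ23,AGL24}.

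For prescribed evaluation points, the breakthrough is due to Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ}. Their \emph{hidden-derivative} method decodes RS codes over prime fields from radius $1-R-\epsilon$ in polynomial time. The versions of Jeronimo \cite{Jer} and of Harsha, Kumar and Saptharishi \cite{HKS} apply to every prime $p\geq n$ and give list size $n^{O_\epsilon(1)}$. Further work in large characteristic is surveyed in \cite[Section 1.2]{CWYZ}.

The case of general finite fields was left open in \cite{BCPZZ}, and some restriction is necessary. In fixed characteristic, full-length RS codes can have lists of size $n^{\Omega(\log n)}$ at a constant distance from capacity. This was shown by Alrabiah, Goyal and Guruswami \cite{AGG}, by Zhu \cite{Zhu}, and by Dao, Kominers, Thaler and Zheng (see the account in \cite{AGG}).

These results leave open the range in which $p$ grows but is much smaller than $k$. There is a concrete obstacle in this range. The method of \cite{BCPZZ} finds a differential equation satisfied by all close polynomials, and then counts its solutions as in \cite{Kop15}. When $p<k$ the count breaks down: already $f'=0$ has $q^{\lceil k/p\rceil}$ solutions. To the best of our knowledge, no polynomial bound up to capacity was known even for the full-length code over $\F_{p^2}$.

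\paragraph{List-recovery of RS codes.}
A code is $(\gamma,\ell,L)$ \emph{list-recoverable} if, for all sets $S_1,\ldots,S_n\subseteq\F_q$ of size at most $\ell$, at most $L$ codewords $c$ satisfy $c_i\in S_i$ for at least $(1-\gamma)n$ indices $i$. List-decoding is the case $\ell=1$. The Johnson radius is now $1-\sqrt{\ell R}$, and random evaluation points give $1-\frac{(\ell+1)R}{R+1}$ by \cite{GST} and capacity by later work (see \cite{LS25}). Over prime fields, every RS code attains capacity with polynomial list size for constant $\ell$ \cite{Jer}. In contrast, Guruswami and Rudra \cite{GR06} used polynomials with values in a subfield to obtain superpolynomial lists over extension fields.

\subsection{Contribution}

We show that it suffices for the characteristic to be any fixed power of the length.

\begin{theorem}[Informal]\label{thm:inf1}
Fix $\epsilon>0$ and $\ell,s\in\mathbb N$. Every RS code of length $n$ and rate $R$ over a field of characteristic at least $n^{1/s}$ is $(1-R-\epsilon,\ell,n^{O(1)})$ list-recoverable. In particular, it is $(1-R-\epsilon,n^{O(1)})$ list-decodable.
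\end{theorem}

The exact statement is Corollary \ref{cor:lr}. The bound does not depend on $q$ or on the evaluation points. The same proof gives mutual correlated agreement up to capacity (Corollary \ref{cor:mca}), which extends the prime-field theorem of \cite{Jer}. Combined with a variant of the example of \cite{GR06}, Theorem \ref{thm:inf1} determines the fields over which full-length codes are list-recoverable up to capacity.

\begin{theorem}[Informal]\label{thm:inf2}
The full-length RS codes over a family of fields $\F_{p^s}$ are list-recoverable up to capacity with polynomial list size if and only if $s$ is bounded on the family.
\end{theorem}

The exact statement is Corollary \ref{cor:iff}. Table \ref{tab} compares our results with earlier ones.

\begin{table}[h]
\centering\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l||c|c|c|c|}
\hline
 & Points & Field & Radius & List size\\
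\hline\hline
\multicolumn{5}{|l|}{\textbf{Upper bounds}}\\ \hline
Johnson bound & any & any & $<1-\sqrt{\ell R}$ & $n^{O(1)}$\\ \hline
\cite{GST} & random & $q\geq n^{O(1)}$ & $1-\frac{(\ell+1)R}{R+1}-\epsilon$ & $O(\ell/\epsilon)$\\ \hline
\cite{AGL24}, $\ell=1$ & random & $q\geq O_\epsilon(n)$ & $1-R-\epsilon$ & $O(1/\epsilon)$\\ \hline
\cite{BCPZZ,Jer,HKS} & any & prime & $1-R-\epsilon$ & $n^{O(1)}$\\ \hline
Corollary \ref{cor:lr} & any & $p\geq n^{\Omega(1)}$ & $1-R-\epsilon$ & $n^{O(1)}$\\ \hline\hline
\multicolumn{5}{|l|}{\textbf{Lower bounds}}\\ \hline
\cite{AGG,Zhu}, $\ell=1$ & all & $p$ fixed & $1-R-\Omega(1)$ & $n^{\Omega(\log n)}$\\ \hline
Proposition \ref{prop:lb}, $\ell=3$ & all & $\F_{p^s}$ & $0$, with $R\approx 2/3$ & $n^{(2^{\lfloor s/2\rfloor}-1)/s}$\\ \hline
\end{tabular}
\caption{List sizes of RS codes, for fixed $\epsilon$ and $\ell$.}
\label{tab}
\end{table}

Our results have three limitations. They are combinatorial, and we do not give a decoding algorithm. The exponent in the list size is computable but enormous; it must grow with $1/\epsilon$ by \cite{AGG}, and with $s$ by Proposition \ref{prop:lb}. Finally, the converse in Theorem \ref{thm:inf2} uses $\ell=3$. For $\ell=1$ we do not know what happens when both $p$ and $s$ tend to infinity.

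\paragraph{Method.}
We show, by induction on $j$, that the Hasse derivatives of order less than $p^j$ of many list elements lie on a variety of bounded dimension and polynomial degree. To pass from $p^j$ to $p^{j+1}$ we need a differential equation in the variable $X^{p^j}$. It must be found by interpolating on the variety already constructed, whose Hilbert function we do not know. The main new step, Proposition \ref{prop:free}, shows that if too many further derivatives were free, then this Hilbert function would grow faster than the dimension allows.

Lemma \ref{lem:interp} is a rank version of the interpolation in \cite{BCPZZ}. The weighted simplex and its harmonic sum also come from that paper, and they appear in Demailly's work on jet differentials \cite{Dem11}. Combining leading terms with the Brunn--Minkowski inequality is an idea of Okounkov \cite{Oko96}. Section \ref{sec:layer} uses standard techniques of differential algebra \cite{Kol73}.

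\section{Definitions and background}

Fix $\epsilon\in(0,1)$ and $\ell,s\in\mathbb N$. From now on, $O(1)$ denotes a quantity bounded in terms of these three parameters only. Fix a finite field $\F$ of characteristic $p$, distinct $\alpha_1,\ldots,\alpha_n\in\F$, and an integer $1\le k\le p^s$ such that $A:=\lceil k+\epsilon n\rceil\le n$. Then $n\geq2$ and
\begin{equation}\label{eq:A}
A\geq \epsilon n,\qquad k\le(1-\epsilon)A.
\end{equation}
The following definition lets us treat list-recovery and correlated agreement together.

\begin{definition}\label{def:pair}
For $i\in[n]$, let $S_i$ be a set of at most $\ell$ affine functions $\F\to\F$. A \emph{pair} is a tuple $(\beta,f)$ with $\beta\in\F$, $f\in\F[X]$ and $\deg f<k$. Its \emph{pattern} is
$$\{(i,\sigma): i\in[n],\ \sigma\in S_i,\ f(\alpha_i)=\sigma(\beta)\}.$$
The pair is \emph{close} if at least $A$ different indices $i$ occur in its pattern.
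\end{definition}

Let $K=\F(X)$, and let $\Omega$ be its algebraic closure. The Hasse derivatives of $f$ are defined by $f(X+T)=\sum_i f^{[i]}(X)T^i$. The \emph{$d$-jet} of a pair is the point
$$(\beta,f^{[0]},\ldots,f^{[d]})\in K^{d+2}.$$
We call its coordinates $Y_{-1},Y_0,\ldots,Y_d$. When $d$ is clear we identify a pair with its jet. The degree of a polynomial in these coordinates is its total degree in the $Y_i$; the variable $X$ is a scalar.

A \emph{variety} is a closed subset of an affine space over $\Omega$. Its degree is the sum of the degrees of its irreducible components. If $V$ is irreducible, $\Omega(V)$ is its function field. We use the following standard facts.

\begin{lemma}[B\'ezout inequality \cite{Hei83}; Hilbert function bound \cite{Cha89}]\label{lem:ag}
Let $V$ be irreducible, of dimension $e$ and degree $\Delta$, and let $D\geq 1$.
\begin{enumerate}
\item If a polynomial of degree at most $D$ does not vanish identically on $V$, then its zero set in $V$ has dimension less than $e$ and degree at most $D\Delta$.
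\item Let $P_0,\ldots,P_a$ have degree at most $D$, with $P_0$ not identically zero on $V$. The closure of the image of $V$ under $(P_1/P_0,\ldots,P_a/P_0)$ has dimension at most $e$ and degree at most $D^e\Delta$.
\item The polynomials of degree at most $D$ span a space of dimension at most $\Delta\binom{D+e}{e}\le\Delta(D+1)^e$ on $V$.
\end{enumerate}
\end{lemma}

By (2), linear projections do not increase the degree. Hence, if some coordinates are algebraically dependent on $V$, then they satisfy a nonzero relation of degree at most $\Delta$: project to a minimal dependent subset, whose image is a hypersurface.

\begin{lemma}[Brunn--Minkowski inequality, see \cite{Gar02}]\label{lem:bm}
Nonempty compact sets $E,E'\subset\mathbb R^M$ satisfy $\vol(E+E')^{1/M}\geq\vol(E)^{1/M}+\vol(E')^{1/M}$.
\end{lemma}

We call a variety \emph{small} if it has dimension $O(1)$ and degree $n^{O(1)}$. We call a subset of a finite set \emph{large} if its relative size is at least $n^{-O(1)}$. We will pass to large subsets only $O(1)$ times.

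\begin{definition}
A nonempty set $\cP$ of pairs is \emph{generic} in an irreducible variety $V$ if $\cP\subseteq V$, and every polynomial of degree at most $n\ell\deg V$ that vanishes on at least half of $\cP$ vanishes on $V$.
\end{definition}

\begin{lemma}\label{lem:reg}
If a nonempty set $\cP$ of pairs lies on a small variety $V$, then a large subset of $\cP$ is generic in a small irreducible subvariety of $V$.
\end{lemma}

\begin{proof}
Replace $V$ by a component that contains at least a $1/\deg V$ fraction of $\cP$, and discard the other pairs. If the remaining set is not generic, take a polynomial that witnesses this. Replace $V$ by its zero set in $V$, and keep the pairs on that set, which are at least half of them. The dimension drops, and the new degree is at most $n\ell(\deg V)^2$. Repeat. The process stops after $O(1)$ rounds.
\end{proof}

\section{Results and proofs}

All our upper bounds follow from the next theorem.

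\begin{theorem}\label{thm:main}
There is $C=C(\epsilon,\ell,s)$ such that, for any sets $S_1,\ldots,S_n$ as in Definition \ref{def:pair}, the close pairs have at most $n^C$ distinct patterns.
\end{theorem}

There are at most $2^{n\ell}$ patterns in all, so we may assume that $n$ exceeds any given $O(1)$ bound.

\subsection{An interpolation inequality}

Fix $d$ and a set $\cI\subseteq\{1,\ldots,d\}$. For $-1\le j\le d$, put
$$w(j)=|\{i\in\cI:i\le j\}|.$$
The \emph{weight} of a monomial in $Y_{-1},\ldots,Y_d$ is the sum of $w(j)$ over its factors $Y_j$. Factors are always counted with multiplicity. Let $\cM(B,W)$ be the set of monomials of degree at most $B$ and weight at most $W$. Let $\cM_b(B,W)$ consist of those that have at least $b$ factors with index in $\cI$. For a set $\cP$ of pairs and a set $\cM$ of monomials, $\rk_\cP\cM$ is the rank over $K$ of the matrix of values of $\cM$ on $\cP$.

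\begin{lemma}\label{lem:interp}
Let $\cP$ be a set of close pairs, and let $B,b,m$ be positive integers with $mA>Bk$. For every $W$,
$$(mA-Bk)\,\rk_\cP\cM_b(B,W)\le n\ell m\,\rk_\cP\cM(B,W-b+m).$$
\end{lemma}

\begin{proof}
Let $a$ and $a'$ be the ranks on the left and on the right. Choose $Q_1,\ldots,Q_a\in\cM_b(B,W)$ that are linearly independent on $\cP$. Consider $Q=\sum_t h_tQ_t$, where $h_t\in\F[X]$ has degree less than $mA-Bk$. There are $(mA-Bk)a$ unknown coefficients.

Fix $i\in[n]$ and $\sigma\in S_i$. Put $T=X-\alpha_i$, and let $\cP'\subseteq\cP$ consist of the pairs with $f(\alpha_i)=\sigma(\beta)$. For such a pair, $g=(f-\sigma(\beta))/T$ is a polynomial. With the convention $g^{[-1]}=\sigma(\beta)$, we have
\begin{equation}\label{eq:shift}
f^{[j]}=Tg^{[j]}+g^{[j-1]}\qquad(j\geq0).
\end{equation}
Let $\Gamma\subseteq\F[X]^{\cP'}$ be the $\F[X]$-module generated by the values of the monomials of $\cM(B,W-b+m)$ at $(\beta,g^{[0]},\ldots,g^{[d]})$. By \eqref{eq:shift}, $g^{[j]}$ is a $K$-linear combination of $1,\beta,f^{[0]},\ldots,f^{[j]}$, with coefficients that do not depend on the pair. Since $w$ is nondecreasing, $\Gamma$ is a free module of rank at most $a'$.

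Substitute \eqref{eq:shift} in $Q_t$ and expand. A term that uses the first summand at least $m$ times is divisible by $T^m$. Any other term uses the second summand for more than $b-m$ factors with index in $\cI$. Each such choice lowers the weight by one, and no choice raises it, so the term belongs to $\Gamma$. Thus, modulo $T^m$, the vector of values of $Q$ on $\cP'$ lies in an image of $\Gamma/T^m\Gamma$, which has dimension at most $ma'$ over $\F$. Requiring all these values to be divisible by $T^m$ therefore imposes at most $ma'$ linear conditions.

If the asserted inequality fails, some nonzero $(h_1,\ldots,h_a)$ satisfies the conditions for all $(i,\sigma)$. The value of $Q$ at any pair of $\cP$ is then a polynomial in $X$ of degree less than $mA$, with $A$ roots of multiplicity at least $m$. So $Q$ vanishes on $\cP$, contrary to the choice of the $Q_t$.
\end{proof}

\subsection{There are few free derivatives}

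Write $\cI=\{i_1<\cdots<i_M\}$ and $y_u=Y_{i_u}$, so that $y_u$ has weight $u$. For $c\in\mathbb R^M$ put $|c|=\sum_u c_u$ and $\wt(c)=\sum_u uc_u$. The weight of a polynomial in $y_1,\ldots,y_M$ is the largest $\wt(c)$ over its monomials $y^c$.

\begin{proposition}\label{prop:free}
For every $r$ there is $M_0(r)$, depending also on $\epsilon$ and $\ell$, with the following property. Let $M\geq M_0(r)$, and let $n$ be sufficiently large in terms of $M,r,\epsilon,\ell$. Let a set $\cP$ of close pairs be generic in a variety $V$ of jets of order at least $d$. Then there is no field $\Omega\subseteq\cK\subseteq\Omega(V)$, of transcendence degree at most $r$ over $\Omega$, such that
\begin{enumerate}
\item $y_1,\ldots,y_M$ are algebraically independent over $\cK$, and
\item for $-1\le j\le d$, the function $Y_j$ is an element of $\cK[y_1,\ldots,y_M]$ of weight at most $w(j)$.
\end{enumerate}
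\end{proposition}

\begin{proof}
Put $\kappa=\lceil9/\epsilon\rceil$, $H=\sum_{u\le M}1/u$ and $\lambda=(M+1)/H\geq2$. Choose $M_0(r)$ so that $M\geq M_0(r)$ implies
\begin{equation}\label{eq:M0}
H\geq2\kappa,\qquad e^{H/(2\kappa+2)}\geq\frac{2\ell\kappa}{\epsilon}(\kappa+3)^{r+1}.
\end{equation}
Suppose that $\cK$ exists, and let $\Delta=\deg V$. Let $U(B,W)$ and $U_b(B,W)$ be the $\Omega$-spans of $\cM(B,W)$ and $\cM_b(B,W)$ in $\cK[y_1,\ldots,y_M]$. For $B\le n\Delta$, genericity shows that their dimensions equal the corresponding ranks on $\cP$.

The simplex $\{x\in\mathbb R^M_{\geq0}:\wt(x)\le W\}$ has volume $\omega W^M$, where $\omega=(M!)^{-2}$. It contains at most $\omega(W+M^2)^M$ integer points, as one sees by attaching a unit cube to each. Define
$$\rho(B)=\max_{B\le W\le\lambda B}\frac{\dim U(B,W)}{\omega(W+M^2)^M}.$$
The projection of $V$ to $Y_{-1},\ldots,Y_d$ has dimension at most $r+M$. By Lemma \ref{lem:ag},
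\begin{equation}\label{eq:upper}
\rho(B)\le\omega^{-1}2^{r+M}\Delta B^r.
\end{equation}
We will show that $\rho$ grows faster than this. Fix an integer $B\geq M^2$ with $B':=(\kappa+3)B\le n\Delta$. Let $W_0$ attain the maximum in $\rho(B)$, and put
$$W_1=\lambda\kappa B,\qquad W=W_0+W_1,\qquad b=(\kappa-2)B.$$

\begin{claim}\label{cl:bm}
We have $\dim U_b(B',W+B)\geq\frac12\rho(B)\,\omega W^M$.
\end{claim}

\begin{proof}
Let
$$\Sigma=\{x\in\mathbb R^M_{\geq0}:\wt(x)\le W_1,\ (\kappa-1)B\le|x|\le(\kappa+1)B\}.$$
For a uniform point $x$ of the simplex $\wt(x)\le W_1$, the numbers $ux_u/W_1$ are the coordinates of a uniform point of the standard simplex. They have mean $1/(M+1)$, variance at most $1/(M+1)^2$, and negative covariances. So $|x|$ has mean $\kappa B$ and variance at most $2\kappa^2B^2/H^2$. Chebyshev's inequality and \eqref{eq:M0} give $\vol\Sigma\geq\frac12\omega W_1^M$.

Let $\Sigma'\subset\mathbb Z_{\geq 0}^M$ be obtained by rounding down the points of $\Sigma+[0,1]^M$. Since $B\geq M^2$, every $c'\in\Sigma'$ satisfies $b\le|c'|\le(\kappa+2)B$ and $\wt(c')\le W_1+B$. Writing $U=U(B,W_0)$ and $U'=U_b(B',W+B)$, we obtain $y^{c'}U\subseteq U'$ for all $c'\in\Sigma'$.

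Order the monomials $y^c$ lexicographically. Let $g_U(c)$ be the dimension over $\Omega$ of the space of coefficients of $y^c$ in those elements of $U$ that contain no larger monomial. Define $g_{U'}$ in the same way. Then $\dim U=\sum_cg_U(c)$, and likewise for $U'$. Also $g_{U'}(c+c')\geq g_U(c)$ for $c'\in\Sigma'$. Hence, with $E_a=\{c:g_U(c)\geq a\}$,
$$\dim U=\sum_{a\geq1}|E_a|,\qquad \dim U'\geq\sum_{a\geq1}|E_a+\Sigma'|.$$
By hypothesis (2), every $c\in E_a$ has $\wt(c)\le W_0$. So $|E_a|=\mu_a\,\omega(W_0+M^2)^M$ with $\mu_a\le1$, and $\sum_a\mu_a=\rho(B)$. The unit cubes attached to $E_a+\Sigma'$ cover $(E_a+[0,1]^M)+\Sigma$. If $E_a$ is nonempty, Lemma \ref{lem:bm} gives
$$|E_a+\Sigma'|\geq\omega\left(\mu_a^{1/M}W_0+2^{-1/M}W_1\right)^M\geq\frac{\mu_a}2\,\omega W^M.$$
Summing over $a$ proves the claim.
\end{proof}

Now put $m=(\kappa-5)B$. By \eqref{eq:A},
$$mA-B'k\geq AB\big(\epsilon(\kappa+3)-8\big)\geq AB\geq\epsilon nB.$$
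As $b-m=3B$, Lemma \ref{lem:interp} gives
$$\dim U_b(B',W+B)\le\frac{\ell\kappa}\epsilon\dim U(B',W-2B).$$
We have $B'\le W-2B\le\lambda B'$ and $M^2\le B$, so the last dimension is at most $\rho(B')\,\omega(W-B)^M$. Moreover, $W\le\lambda(\kappa+1)B$ and $M/\lambda\geq H/2$. Together with Claim \ref{cl:bm} and \eqref{eq:M0}, this yields
$$\frac{\rho(B')}{\rho(B)}\geq\frac\epsilon{2\ell\kappa}\left(\frac W{W-B}\right)^M\geq\frac\epsilon{2\ell\kappa}\,e^{MB/W}\geq\frac\epsilon{2\ell\kappa}\,e^{H/(2\kappa+2)}\geq(\kappa+3)^{r+1}.$$

Iterate this inequality from $B=M^2$. We reach a value $B>n\Delta/(\kappa+3)$ with
$$\rho(B)\geq\rho(M^2)\,(B/M^2)^{r+1}.$$
Since $U(M^2,M^2)$ contains $1$, the number $\rho(M^2)$ is bounded below in terms of $M$. Comparing with \eqref{eq:upper}, we find that $B/\Delta$ is bounded in terms of $M$ and $r$. This is a contradiction for large $n$.
\end{proof}

\subsection{\texorpdfstring{From order $p^j$ to order $p^{j+1}$}{Passing to the next power of p}}\label{sec:layer}

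Fix $N=p^j<k$, and put $Z=X^N$ and $K_0=\F(Z)$. Write
$$f=\sum_{l=0}^{N-1}X^lF_l(Z).$$
The vector $F^{(t)}=(d^tF_l/dZ^t)_{l<N}\in K_0^N$ is called \emph{row $t$} of the pair. Expanding $f(X+T)$ and using $(X+T)^N=Z+T^N$, we get, for $i<N$ and $t<p$,
\begin{equation}\label{eq:rows}
t!\,f^{[i+Nt]}=L_i(F^{(t)}),\qquad\text{where}\quad L_i(v)=\sum_{l\geq i}\binom liX^{l-i}v_l.
\end{equation}
The forms $L_0,\ldots,L_{N-1}$ are linearly independent. So, for $h<p$, the jet of order $N(h+1)-1$ and the point $(\beta,F^{(0)},\ldots,F^{(h)})$ differ by an invertible linear change of coordinates. We use both coordinate systems. The advantage of the second is that pairs have their coordinates in $K_0$, where we can differentiate with respect to $Z$.

Let $Q$ be a polynomial over $K_0$ in $Y_{-1}$ and the variables $F_l^{(t)}$. We write $Q_{l,t}$ for its partial derivative with respect to $F_l^{(t)}$. Its \emph{total derivative} $\partial Q$ is defined by the derivation that acts as $d/dZ$ on coefficients, kills $Y_{-1}$, and sends $F_l^{(t)}$ to $F_l^{(t+1)}$. We have $\deg\partial Q\le\deg Q$. If $Q$ vanishes at a pair, then so does $\partial Q$.

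For the rest of this subsection, $\cP$ is a set of close pairs that is generic in a variety $V$ of degree $\Delta$, with coordinates $Y_{-1}$ and rows $0,\ldots,h$, where $h<p$. For $t\le h$ we use the following notation.
\begin{itemize}
\item $\cF_t\subseteq\Omega(V)$ is the field generated over $\Omega$ by $Y_{-1}$ and rows $0,\ldots,t$. Its transcendence degree over $\Omega$ is $\delta_t$.
\item $\cE_t$ is the set of polynomials over $K_0$ in $Y_{-1}$ and rows $0,\ldots,t$ that have degree at most $\Delta$ and vanish on $V$.
\item The \emph{$t$-symbol} of $Q\in\cE_t$ is the vector $(Q_{l,t})_{l<N}\in\cF_t^N$. The span of all $t$-symbols has codimension $\tau_t$.
\end{itemize}

\begin{lemma}\label{lem:symbol}
For $t<h$ we have $\tau_{t+1}\le\tau_t$ and $\delta_{t+1}\le\delta_t+\tau_t$. For $t\le h$ we have $\delta_t\geq(t+1)\tau_t$.
\end{lemma}

\begin{proof}
Let $t<h$ and $Q\in\cE_t$. Then $\partial Q$ vanishes on $\cP$, so $\partial Q\in\cE_{t+1}$ by genericity. It is affine in row $t+1$, and its $(t+1)$-symbol is the $t$-symbol of $Q$. This gives $\tau_{t+1}\le\tau_t$. It also shows that row $t+1$ satisfies an affine system of rank $N-\tau_t$ over $\cF_t$, which gives $\delta_{t+1}\le\delta_t+\tau_t$.

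For the last assertion, choose a set $\Lambda$ of $\tau_t$ indices such that no nonzero vector in the span of the $t$-symbols is supported on $\Lambda$. We show that the functions $F_l^{(u)}$, for $l\in\Lambda$ and $u\le t$, are algebraically independent on $V$.

Suppose not, and let $Q$ be a nonzero relation among them, over $\Omega$, of least degree. Then $\deg Q\le\Delta$. Expand the coefficients of $Q$ in a basis of $\Omega$ over $K_0$. Each component vanishes on $\cP$, and hence on $V$. So we may assume that $Q$ has coefficients in $K_0$. By minimality, $Q$ is not a $p$th power over $\Omega$, so it has a nonzero partial derivative. Let $u$ be the largest row for which some $Q_{l,u}$ is a nonzero polynomial. By minimality again, this $Q_{l,u}$ does not vanish on $V$.

The variables of rows above $u$ occur in $Q$ only through their $p$th powers, which $\partial$ kills. It follows by induction on $a\le t-u$ that $\partial^aQ$ involves only rows $0,\ldots,t$, that its partial derivatives in row $u+a$ are the polynomials $Q_{l,u}$, and that those in higher rows are zero. So $\partial^{t-u}Q\in\cE_t$ has a nonzero $t$-symbol supported on $\Lambda$, a contradiction.
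\end{proof}

The next lemma adds rows to $V$. Each new row costs at most $\tau_h$ dimensions.

\begin{lemma}\label{lem:prolong}
Let $h\le h'<\min(p,n)$ and $e=\dim V+(h'-h)\tau_h$. For at least half of $\cP$, the point $(\beta,F^{(0)},\ldots,F^{(h')})$ lies on one variety that projects into $V$, has dimension at most $e$, and has degree at most $\Delta(3n^2\Delta)^e$.
\end{lemma}

\begin{proof}
Choose $N-\tau_h$ elements $Q$ of $\cE_h$ with independent $h$-symbols. Choose a maximal minor $G$ of the matrix $(Q_{l,h})$ that does not vanish on $V$; if there are no equations, take $G=1$. Let $\Lambda$ be the set of the $\tau_h$ columns not used by $G$, and put $D=n\Delta$. As $\deg G\le D$, genericity shows that $G\neq0$ on at least half of $\cP$. We keep only these pairs.

Call $Y_{-1}$, rows $0,\ldots,h$, and the variables $F_l^{(t)}$ with $l\in\Lambda$, $t>h$, the \emph{parameters}. Cramer's rule, applied to the equations $\partial Q=0$, gives $F_l^{(h+1)}=P_{l,1}/G$ for $l\notin\Lambda$, where $P_{l,1}$ is a polynomial in the parameters of degree at most $D$.

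For a polynomial $P$ in the parameters, let $\tilde\partial P$ be $G\,\partial P$ with each $GF_l^{(h+1)}$, $l\notin\Lambda$, replaced by $P_{l,1}$. This is a polynomial in the parameters, of degree at most $\deg P+D$. Repeated differentiation gives
$$F_l^{(h+u)}=\frac{P_{l,u}}{G^{2u-1}},\qquad P_{l,u+1}=G\,\tilde\partial P_{l,u}-(2u-1)P_{l,u}\,\tilde\partial G.$$
Here $P_{l,u}$ has degree at most $(2u-1)D$ and involves only parameters in rows up to $h+u$. So the required points lie in the image of $V\times\Omega^{(h'-h)\tau_h}$ under a rational map with common denominator $G^{2n}$, all of whose polynomials have degree at most $3nD$. Apply Lemma \ref{lem:ag}(2).
\end{proof}

We now show that new rows are free of cost after a bounded number of them.

\begin{lemma}\label{lem:stop}
For every $r$ there is $h(r)$, depending also on $\epsilon$ and $\ell$, such that the following holds when $n$ is sufficiently large in terms of $r,\epsilon,\ell$. If $h=h(r)<p$ and $\delta_0\le r$, then $\tau_h=0$.
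\end{lemma}

\begin{proof}
Put $\phi_t=\delta_t-(t+1)\tau_t$. By Lemma \ref{lem:symbol}, $0\le\tau_t,\phi_t\le r(t+1)$. If $\tau_{t+1}=\tau_t$, then $\phi_{t+1}\le\phi_t$, with equality exactly when $\delta_{t+1}=\delta_t+\tau_t$. So the sequence $(\tau_t,\phi_t)$ is lexicographically nonincreasing.

Put $J(t)=M_0(r(t+2))$. Consider all finite lexicographically nonincreasing sequences of pairs of integers, with $t$th term in $[0,r(t+1)]^2$, that are not constant on any interval $[t,t+J(t)+1]$ contained in their domain. They form a finitely branching tree. It has no infinite branch, because an infinite nonincreasing sequence is eventually constant. By K\H{o}nig's lemma the tree is finite. Let $h(r)$ exceed its depth.

With this choice, there are $t_0$ and $J=J(t_0)$ such that $t_0+J+1\le h$ and, with $\tau=\tau_{t_0}$,
\begin{equation}\label{eq:stable}
\delta_{t+1}=\delta_t+\tau\qquad\text{for }t_0\le t\le t_0+J.
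\end{equation}
As $\tau_h\le\tau$, it suffices to show that $\tau=0$. Suppose that $\tau\geq1$. We will verify the hypotheses of Proposition \ref{prop:free} for $\cK=\cF_{t_0+1}$, whose transcendence degree is at most $r(t_0+2)$.

Define the \emph{excess} of row $t$ to be $\max(0,t-t_0-1)$. The excess of a monomial is the sum of the excesses of the rows of its factors.

\begin{claim}\label{cl:excess}
Let $Q\in\cE_{t_0}$, $1\le e\le J$ and $t=t_0+1+e$. On $V$, the function $\sum_lQ_{l,t_0}F_l^{(t)}$ equals a polynomial all of whose monomials have excess at most $e-1$.
\end{claim}

\begin{proof}
The polynomial $\partial^{e+1}Q$ vanishes on $V$. It is the sum of $\sum_lQ_{l,t_0}F_l^{(t)}$ and terms that do not involve row $t$. Take a monomial of one of these other terms, and let $t_1,\ldots,t_\nu$ be the rows of its factors that lie above row $t_0$. We have $\sum_a(t_a-t_0)\le e+1$, since $\partial$ was applied $e+1$ times. If $\nu\geq2$, the excess is at most $e+1-\nu\le e-1$. If $\nu=1$, it is at most $e-1$ because $t_1<t$. If $\nu=0$, it is zero.
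\end{proof}

View the $t_0$-symbols as linear forms on $\cK^N$, and let $\mathcal S$ be their span over $\cK$. Call $i<N$ a \emph{pivot} if $L_i\notin\mathcal S+\operatorname{span}(L_0,\ldots,L_{i-1})$. There are exactly $\tau$ pivots. Modulo $\mathcal S$, each $L_i$ is a $\cK$-linear combination of the forms $L_{i'}$ with $i'\le i$ a pivot. Put
$$\cI=\{i+N(t_0+1+e):i\text{ a pivot},\ 1\le e\le J\},\qquad M=\tau J,\qquad d=N(t_0+J+2)-1,$$
and define $w$ and $y_1,\ldots,y_M$ from $\cI$ as before. We say that $Y_{i+Nt}$, for $i<N$, belongs to row $t$. On the row of excess $e\geq1$, the function $w$ takes values between $\tau(e-1)$ and $\tau e$.

We show by induction on the excess that each $Y_a$, $a\le d$, is a polynomial in $y_1,\ldots,y_M$ over $\cK$ of weight at most $w(a)$. The coordinate $Y_{-1}$ and the rows of excess zero lie in $\cK$. Let $Y_a$ belong to the row of excess $e\geq1$. By induction and \eqref{eq:rows}, every coordinate in a row of excess $e'<e$ has weight at most $\tau e'$, in either coordinate system. So the polynomials in Claim \ref{cl:excess} have weight at most $\tau(e-1)\le w(a)$. By \eqref{eq:rows} and the choice of the pivots, $Y_a$ is a $\cK$-linear combination of such polynomials and of coordinates $Y_{a'}$ with $a'\in\cI$ and $a'\le a$. Hence it has weight at most $w(a)$.

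In particular, $\cF_{t_0+J+1}=\cK(y_1,\ldots,y_M)$. By \eqref{eq:stable} this field has transcendence degree $\tau J=M$ over $\cK$, so the $y_u$ are algebraically independent over $\cK$. Since $M_0(r(t_0+2))\le M\le rh$, this contradicts Proposition \ref{prop:free} for large $n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and its consequences}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose one close pair for each pattern that occurs, and let $\mathcal L$ be the set of these pairs. We may assume that $\mathcal L$ is nonempty. We show by induction on $j\le s$ that the jets of order $\min(p^j,k)-1$ of a large subset of $\mathcal L$ lie on a small variety.

For $j=0$ take the plane $\Omega^2$. Assume the statement for $j$. If $p^j\geq k$ there is nothing to prove, so let $N=p^j<k$. By Lemma \ref{lem:reg} and \eqref{eq:rows}, a large subset of $\mathcal L$ is generic in a small variety with coordinates $Y_{-1}$ and row $0$. Let $r=O(1)$ be its dimension. Then $\tau_0\le r$ by Lemma \ref{lem:symbol}. Put $h'=\min(p,n)-1$.

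If $h'<h(r)$, Lemma \ref{lem:prolong} gives a small variety for rows $0,\ldots,h'$ directly. Otherwise, use Lemma \ref{lem:prolong} to reach row $h(r)$, and then apply Lemma \ref{lem:reg}. We obtain a large subset that is generic in a small variety with $\delta_0\le r$. By Lemma \ref{lem:stop}, $\tau_{h(r)}=0$. A second application of Lemma \ref{lem:prolong} reaches row $h'$ without increasing the dimension, so the resulting variety is again small. In both cases $N(h'+1)\geq\min(p^{j+1},k)$, and a projection completes the induction.

Since $k\le p^s$, Lemma \ref{lem:reg} now gives a large subset $\cP\subseteq\mathcal L$ that is generic in a variety $V$ of $(k-1)$-jets. For $i\in[n]$ and $\sigma\in S_i$, consider the affine form
$$\sum_{u=0}^{k-1}(\alpha_i-X)^uY_u-\sigma(Y_{-1}).$$
By Taylor's formula, its value at a pair is $f(\alpha_i)-\sigma(\beta)$. Multiply together those forms that do not vanish identically on $V$. The product has degree at most $n\ell$ and does not vanish identically on $V$, so it is nonzero on more than half of $\cP$. All these pairs have the same pattern, namely the set of $(i,\sigma)$ whose form vanishes on $V$. As the patterns in $\mathcal L$ are distinct, $|\cP|=1$. Therefore $|\mathcal L|\le n^{O(1)}$.
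\end{proof}

\begin{corollary}\label{cor:lr}
For all $\epsilon\in(0,1)$ and $\ell,s\in\mathbb N$ there is $C$ with the following property. Every $[n,k]$ RS code over a finite field of characteristic $p$, with $k\le p^s$ and rate $R\le1-\epsilon$, is $(1-R-\epsilon,\ell,n^C)$ list-recoverable. In particular, it is $(1-R-\epsilon,n^C)$ list-decodable.
\end{corollary}

\begin{proof}
Regard the elements of the input lists as constant functions, and take $\beta=0$. The pattern of a close pair specifies at least $k$ values of $f$, so it determines $f$. Apply Theorem \ref{thm:main}.
\end{proof}

\begin{corollary}[Mutual correlated agreement]\label{cor:mca}
For all $\epsilon\in(0,1)$ and $s\in\mathbb N$ there is $C$ such that the following holds for every RS code over $\F_q$ as in Corollary \ref{cor:lr} and all $v,v'\in\F_q^n$. For all but at most $n^C$ values $\beta\in\F_q$, whenever $v+\beta v'$ agrees with a codeword on a set $I$ of at least $k+\epsilon n$ coordinates, each of $v$ and $v'$ agrees with a codeword on $I$.
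\end{corollary}

\begin{proof}
Let $S_i$ consist of the single function $\beta\mapsto v_i+\beta v_i'$. For each exceptional $\beta$, choose a polynomial $f_\beta$ and a set $I_\beta$ that witness the failure. The pair $(\beta,f_\beta)$ is close. Suppose that two exceptional values $\beta\neq\beta'$ give the same pattern. Then $g=(f_\beta-f_{\beta'})/(\beta-\beta')$ agrees with $v'$ on $I_\beta$, and $f_\beta-\beta g$ agrees with $v$ there, a contradiction. So the patterns are distinct, and Theorem \ref{thm:main} applies.
\end{proof}

We turn to the converse. We use the subfield-valued polynomials of \cite{GR06}, raised to a power so that the input lists do not grow with $p$.

\begin{proposition}\label{prop:lb}
Let $q=p^s$. The full-length RS code over $\F_q$ of dimension $\lceil2q/3\rceil$ has at least $p^{2^{\lfloor s/2\rfloor}-1}$ codewords with all entries in $\{0,1,-1\}$.
\end{proposition}

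\begin{proof}
Identify $\{0,\ldots,s-1\}$ with $\mathbb Z/s$. Let $\mathcal J$ be the family of subsets $J$ with $J\cap(J+1)=\emptyset$. It is closed under shifts, and $|\mathcal J|\geq2^{\lfloor s/2\rfloor}$. Consider the polynomials
$$u=\sum_{J\in\mathcal J}c_JX^{\sum_{j\in J}p^j},\qquad c_J\in\F_q,\quad c_{J+1}=c_J^p.$$
A shift orbit of size $a$ allows $p^a$ choices of its coefficients, so there are $p^{|\mathcal J|}$ such polynomials. Each satisfies $u(\alpha)^p=u(\alpha)$ for all $\alpha\in\F_q$, and so takes values in $\F_p$. Also
$$\deg u\le p^{s-1}+p^{s-3}+\cdots<\frac{pq}{p^2-1}.$$
For $p=2$ the polynomials $u$ themselves are the required codewords. For odd $p$ take $u^{(p-1)/2}$. It has degree less than $q/2$ and values in $\{0,1,-1\}$, and it arises from at most $p$ polynomials $u$.
\end{proof}

\begin{corollary}\label{cor:iff}
For a set $\mathcal Q$ of prime powers, the following are equivalent.
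\begin{enumerate}
\item The degrees of the fields $\F_q$, $q\in\mathcal Q$, over their prime fields are bounded.
\item For all $\epsilon\in(0,1)$ and $\ell\in\mathbb N$ there is $C$ such that, for all $q\in\mathcal Q$, every full-length RS code over $\F_q$ of rate $R\le1-\epsilon$ is $(1-R-\epsilon,\ell,q^C)$ list-recoverable.
\end{enumerate}
\end{corollary}

\begin{proof}
Corollary \ref{cor:lr} shows that (1) implies (2). Conversely, apply (2) with $\epsilon=1/5$ and $\ell=3$. For $q=p^s\geq12$, the code in Proposition \ref{prop:lb} has rate at most $3/4$. Hence $(2^{\lfloor s/2\rfloor}-1)/s\le C$, which bounds $s$.
\end{proof}

\end{document}
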